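# The Cohomology of the Frobenius Kernel of a Quantum Affine Algebra

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

Let $u_\epsilon(\hat{\mathfrak g})$ be the Frobenius kernel of an untwisted quantum affine algebra at a root of unity $\epsilon$ whose order $\ell$ is odd and prime to the dual Coxeter number $h^\vee$ (and to $3$ in type $G_2$). We determine the cohomology groups of $u_\epsilon(\hat{\mathfrak g})$ and of its positive part. We show that the affine Lie algebra $\hat{\mathfrak g}$ acts on the homology of the positive part, at the fractional level $-h^\vee+h^\vee/\ell$. The resulting representation is the direct sum of all the principal admissible representations of this level, each occurring once. It follows that $u_\epsilon(\hat{\mathfrak g})$ has no cohomology in odd degrees. The homological degree grades each admissible representation, and the contravariant form is definite on the graded pieces, with alternating signs. This gives a recursion for all the Betti numbers. The proofs use mixed Hodge modules on configuration spaces.

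## 0. Introduction

Let $U_\epsilon^{\rm res}(\mathfrak g)$ be Lusztig's quantum group attached to a finite-dimensional complex simple Lie algebra $\mathfrak g$ and a root of unity $\epsilon$ of odd order $\ell$. The Frobenius homomorphism presents it as an extension of $U(\mathfrak g)$ by the *Frobenius kernel* $u_\epsilon(\mathfrak g)$, the subalgebra generated by the Chevalley generators. There are two basic theorems about this extension. One is Lusztig's tensor product theorem. The other is due to Ginzburg and Kumar [16]: if $\ell$ exceeds the Coxeter number, the cohomology of $u_\epsilon(\mathfrak g)$ vanishes in odd degrees and is the coordinate ring of the nilpotent cone. They deduce this from the fact that the cohomology of the Borel part is a polynomial ring.

For the untwisted affine Lie algebra $\hat{\mathfrak g}$, Chari and Pressley [9] classified the finite-dimensional irreducible representations of $U_\epsilon^{\rm res}(\hat{\mathfrak g})$ and proved the tensor product theorem. The characters of these representations were studied in [14] and [22]. The aim of this paper is to supply the cohomological half of the theory.

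The obstacle is that no $\ell$ is large for $\hat{\mathfrak g}$, since infinitely many roots have height divisible by $\ell$. Small values of $\ell$ are difficult even for $\mathfrak g$. They were treated by Bendel, Nakano, Parshall and Pillen [6] for $u_\epsilon(\mathfrak g)$, and by Sawin and Whitehead [24] for the Betti numbers of its positive part. We know of no earlier computation in the affine case, even for $\hat{sl}_2$.

The answer is expressed in terms of representations of fractional level. Let $u^+$ be the positive part of $u_\epsilon(\hat{\mathfrak g})$, and assume that $\ell$ is prime to $h^\vee$, and to $3$ in type $G_2$. We construct an action of the whole of $\hat{\mathfrak g}$ on the homology of $u^+$, and prove in Theorem 8.1 that
$$\operatorname{Tor}^{u^+}_\bullet(\mathbb C,\mathbb C)\ \cong\ \bigoplus_\Lambda L(\Lambda).$$
Here $\Lambda$ runs over the $\ell^{\,\operatorname{rank}\mathfrak g}$ principal admissible weights of Kac and Wakimoto [17], [18] at the level $-h^\vee+h^\vee/\ell$. By Arakawa's theorem [2], the summands are precisely the irreducible modules in category $\mathcal O$ for the simple affine vertex algebra of this level.

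From this we obtain the cohomology of the whole Frobenius kernel (Theorem 8.4). It vanishes in odd degrees, and the endomorphisms of the admissible representations take the place of the functions on the nilpotent cone. Theorem 9.1 determines every Betti number of $u^+$ by a recursion which involves only the root system. It shows, for example, that for $\hat{sl}_2$ the cohomology of the Borel part is not a polynomial ring for any $\ell$.

Our starting point is the theorem of Finkelberg and Schechtman ([7], [19]) that the homology of $u^+$ is the stalk of an intersection cohomology sheaf on a configuration space. We move $\epsilon$ infinitesimally and take the weight filtration of the resulting sheaf, a device due to Beilinson and Bernstein [5]. The deformed sheaf is no longer equivariant under rotation. As a result, the differential on its associated graded does not square to zero, but to a Casimir scalar (Lemma 5.1), and this one identity contains the relations of $\hat{\mathfrak g}$.

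Actions of Lie algebras defined by boundary strata occur, for other spaces, in [8] and [11]. The link between Hodge theory and the signs of invariant forms was proposed by Schmid and Vilonen [25]. The comparison of two Laplacians in Section 9 is in the spirit of [13].

The same vertex algebras arise from four-dimensional superconformal field theories, and physics predicts that they carry a filtration along which the invariant form alternates in sign (see [1] and the references there). Theorem 8.2 produces such a filtration. We do not prove that it is compatible with all vertex operations, and we do not determine the cup product in the cohomology of $u_\epsilon(\hat{\mathfrak g})$.

## 1. Preliminaries

Let $\hat{\mathfrak g}=\hat{\mathfrak n}^-\oplus\hat{\mathfrak h}\oplus\hat{\mathfrak n}^+$ be the untwisted affine Kac–Moody algebra of $\mathfrak g$. It has nodes $\hat I=I\cup\{0\}$, Cartan matrix $(a_{ij})$, simple roots $\alpha_i$, root lattice $\hat Q=Q\oplus\mathbb Z\delta$ and Weyl group $\hat W$, with length function $l$. Normalise the invariant form by $(\alpha_i,\alpha_j)=d_ia_{ij}$, with the $d_i$ coprime positive integers, and write $\|\mu\|^2=(\mu,\mu)$. Fix a real weight $\rho$ equal to $1$ on every simple coroot.

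Throughout, $\ell\ge3$ is odd and prime to $h^\vee$, it is prime to $3$ in type $G_2$, and $\epsilon$ is a primitive $\ell$th root of unity. For $\beta\in\hat Q^+=\sum\mathbb N\alpha_i$, let $|\beta|$ be the height of $\beta$, and set
$$c(\beta)=(\beta,\beta)-2(\rho,\beta),\qquad \lambda_\beta=\frac{\rho-\beta}{\ell}-\rho .\tag{1}$$
Products over $\alpha>0$ run over the positive roots of $\hat{\mathfrak g}$, counted with multiplicity. We put $D_t=\prod_{\alpha>0}(1-te^{-\alpha})$.

Let $U_\epsilon^{\rm res}(\hat{\mathfrak g})$ be as in [9]. Let $u=u_\epsilon(\hat{\mathfrak g})$ be the subalgebra generated by the $e_i^\pm$ and $k_i^{\pm1}$ ($i\in\hat I$), and let $u^\pm$ be generated by the $e_i^\pm$. For a connected $\hat Q^+$-graded algebra $B$, write $H_m(B)_\beta$ for the degree $\beta$ part of $\operatorname{Tor}^B_m$ of the trivial module with itself. The cohomology of $B$ is the graded dual.

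For a non-zero element $\zeta$ of a field containing $\mathbb C$, let $\mathcal B(\zeta)$ be the Nichols algebra. This is the quotient of the free algebra on the $e_i^+$ by the radical of the bilinear form of [21], Chapter 1, taken with $q=\zeta$ and $(e_i^+,e_j^+)=\delta_{ij}$.

**Proposition 1.1.** (a) *We have $u^+=\mathcal B(\epsilon)$, and*
$$\sum_{m,\beta}(-1)^m\dim H_m(u^+)_\beta\,e^{-\beta}=\prod_{\alpha>0}\frac{1-e^{-\alpha}}{1-e^{-\ell\alpha}}.\tag{2}$$

(b) *Let $\zeta$ be transcendental over $\mathbb C$. Then $H_m(\mathcal B(\zeta))_\beta$ is one-dimensional if $\beta=\rho-w\rho$ and $m=l(w)$ for some $w\in\hat W$, and is zero otherwise.*

*Proof.* (a) Let $A$ be the local ring of $\mathbb C[q]$ at $\epsilon$. Let $U_A\subset U_A^{\rm res}$ be the $A$-subalgebras of $U_q(\hat{\mathfrak g})$ generated by the $e_i^+$ and by their divided powers, respectively. The form pairs $U_A$ with $U_A^{\rm res}$ into $A$.

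The basis of [3] consists of the ordered monomials in real root vectors $E_\alpha$ and commuting imaginary root vectors $h_{i,r}$ ($i\in I$, $r>0$). These vectors lie in $U_A$, because the denominators in the braid group operators are units of $A$. Replacing $E_\alpha^n$ by its divided power and $h_{i,r}$ by $h_{i,r}/[r]_q$ gives the *divided monomials*. They lie in $U_A^{\rm res}$, by [9], equation (9) and Corollary 5.2.

By [10], the form is the tensor product of its restrictions to the polynomial rings in each $E_\alpha$ and in the $h_{i,r}$. Up to units, $(E_\alpha^n,E_\alpha^n)=[n]_{q_\alpha}!$. On the imaginary part the form is induced, again up to units, by
$$(h_{i,r},h_{j,s})=\delta_{rs}\,[r]_q\,[d_ia_{ij}]_{q^r}.$$
At a root of unity $x$ of odd order, $\det([d_ia_{ij}]_x)_{i,j\in I}$ vanishes only in the following cases (compare [4]): type $A_n$ with $x\ne1=x^{n+1}$, and types $E_6$ and $G_2$ with $x$ of order $3$. Our hypotheses exclude these for $x=\epsilon^r$.

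So the pairing between monomials and divided monomials is perfect over $A$, and therefore the monomials span $U_A$. A monomial containing some $E_\alpha^\ell$, or some $h_{i,r}$ with $\ell\mid r$, maps to zero in $u^+$. On the span of the remaining monomials the form is non-degenerate at $\epsilon$. Hence $u^+=\mathcal B(\epsilon)$, and the character of $u^+$ is the inverse of the right-hand side of (2). The bar complex now gives (2).

(b) The algebra $\mathcal B(q)$ has a free $\mathbb C[q,q^{-1}]$-form which specialises to $U(\hat{\mathfrak n}^+)$ at $q=1$ ([21], Chapter 33). The homology of $\hat{\mathfrak n}^+$ is as stated, by [15]. Under specialisation of the bar complex, dimensions of homology can only increase and Euler characteristics are unchanged. Since there is at most one class in each weight, (b) follows. ∎

## 2. Representation Theory of $\hat{\mathfrak g}$

Let $L(\Lambda)$ be the irreducible representation of $\hat{\mathfrak g}$ with highest weight $\Lambda$. The integral Weyl group $\hat W(\Lambda)$ is generated by the reflections in the real coroots on which $\Lambda$ is an integer. It is a Coxeter group, with length function $l_\Lambda$. We call $\Lambda$ *regular dominant* if $\Lambda+\rho$ takes none of the values $0,-1,-2,\dots$ on a positive real coroot.

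Put $\Lambda_w=w\rho/\ell-\rho$. Let $W^\ell$ be the set of $w\in\hat W$ for which $\Lambda_w$ is regular dominant, and write $L_w=L(\Lambda_w)$. These representations have level $k=-h^\vee+h^\vee/\ell$.

Let $\omega_0$ be the fundamental weight at the node $0$. The *principal admissible weights* of level $k$ are, modulo $\mathbb C\delta$, the regular dominant weights $\Lambda$ for which $\Lambda+\rho$ is conjugate to $k\omega_0+\rho$ under the extended affine Weyl group [18].

**Lemma 2.1.** (a) *Every element of $\hat W\rho$ is uniquely of the form $yw\rho$, with $w\in W^\ell$ and $y\in\hat W(\Lambda_w)$.*

(b) *The set $W^\ell$ has $\ell^{|I|}$ elements, and the weights $w\rho$ ($w\in W^\ell$) are distinct modulo $\ell Q+\mathbb C\delta$.*

(c) *Modulo $\mathbb C\delta$, the $\Lambda_w$ ($w\in W^\ell$) are the principal admissible weights of level $k$.*

*Proof.* Part (a) holds because $\rho$ is regular and of positive level.

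Let $\bar\rho$ be the finite part of $\rho$, let $Q'$ be the lattice spanned by the long roots, and let $\theta$ be the highest root. The group $\hat W=W\ltimes Q'$ acts on $(\bar\rho+Q)/\ell Q$, with $\xi\in Q'$ acting as translation by $h^\vee\xi$. By our hypotheses on $\ell$, this action is transitive. The stabiliser of the class of $\ell\bar\rho$ is $W\ltimes\ell Q'$, which is generated by the reflections in the $\alpha_i$ ($i\in I$) and in $\ell\delta-\theta$.

A reflection fixes the class of $w\rho$ exactly when it is integral for $\Lambda_w$. Hence the stabiliser of this class is $\hat W(\Lambda_w)$ for every $w$, and (b) follows.

Now take $w\in W^\ell$ with $w\rho$ in the class of $\ell\bar\rho$. Then $w\rho/\ell$ takes positive integer values on the coroots of the $\alpha_i$ ($i\in I$) and of $\ell\delta-\theta$. The sum of these values, weighted by the dual Kac labels, is $h^\vee$, so they all equal $1$. Thus $\Lambda_w\equiv k\omega_0$. Since diagram automorphisms fix $\rho$ modulo $\mathbb C\delta$, this proves (c). ∎

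The next result is known. The character formula is due to Kac and Wakimoto [17]. The homology is obtained by transporting the Bernstein–Gelfand–Gelfand resolution of the trivial module along Fiebig's equivalence of non-critical blocks [12].

**Proposition 2.2.** *Let $\Lambda=\Lambda_w$ with $w\in W^\ell$. Then $H_j(\hat{\mathfrak n}^-,L_w)$ has the weights $y(\Lambda+\rho)-\rho$, for $y\in\hat W(\Lambda)$ with $l_\Lambda(y)=j$, each with multiplicity one. In particular,*
$$\operatorname{ch}L_w=D_1^{-1}\sum_{y\in\hat W(\Lambda)}(-1)^{l(y)}e^{y(\Lambda+\rho)-\rho}.$$

Expand the numerator of (2) by the Weyl–Kac denominator identity, and group the terms as in 2.1(a). By 2.2, we obtain
$$\sum_{m,\beta}(-1)^m\dim H_m(u^+)_\beta\,e^{\lambda_\beta}=\sum_{w\in W^\ell}(-1)^{l(w)}\operatorname{ch}L_w.\tag{3}$$
We shall show that (3) comes from an action of $\hat{\mathfrak g}$, and that there is no cancellation on its left-hand side.

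## 3. Some Sheaves

Let $X=\mathbb C$. For $\beta=\sum n_i\alpha_i$ of height $n$, let $X^\beta=\prod_i\operatorname{Sym}^{n_i}X$. Its points are divisors $\sum\gamma_pz_p$, with the $z_p\in X$ distinct and the $\gamma_p\in\hat Q^+$ non-zero. We stratify $X^\beta$ by the multiset of the $\gamma_p$. A term with $|\gamma_p|\ge2$ is called a *cluster*. Let $j$ be the inclusion of the open stratum, on which there are no clusters.

A point of the open stratum consists of distinct points $z_1,\dots,z_n$ with colours $i_1,\dots,i_n\in\hat I$. Put
$$\Delta_\beta=\prod_{a\ne b}(z_a-z_b)^{(\alpha_{i_a},\alpha_{i_b})}.$$
This function is homogeneous of degree $c(\beta)$. Let $\mathcal K_\zeta$ be the rank one local system on $\mathbb C^\times$ with monodromy $\zeta$, and put
$$\mathcal L_\beta(\zeta)=\Delta_\beta^*\mathcal K_\zeta\otimes\operatorname{sgn}[n],\qquad \mathcal I_\beta=j_{!*}\mathcal L_\beta(\epsilon),$$
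where $\operatorname{sgn}[n]$ is the descent of $\mathbb C_X[1]^{\boxtimes n}$.

**Theorem 3.1** ([7], Part II; [19], Section 3.3). *The stalk of $j_{!*}\mathcal L_\beta(\zeta)$ at the origin has cohomology $H_m(\mathcal B(\zeta))_\beta$ in degree $-m$.*

These sheaves *factorise*. Addition $X^\gamma\times X^\beta\to X^{\gamma+\beta}$ is étale on the set of disjoint pairs. There $\Delta_{\gamma+\beta}=\Delta_\gamma\Delta_\beta\Delta_{\gamma,\beta}$, with $\Delta_{\gamma,\beta}$ invertible. So $\mathcal I_{\gamma+\beta}$ pulls back to $\mathcal I_\gamma\boxtimes\mathcal I_\beta$, twisted by $\Delta_{\gamma,\beta}^*\mathcal K_\epsilon$, and these isomorphisms are commutative and associative. If $\gamma\in\ell\hat Q$ and the first divisor is a single cluster, every exponent in $\Delta_{\gamma,\beta}$ is divisible by $\ell$. The twist is then canonically trivial.

All our sheaves underlie mixed Hodge modules [23], with scalars extended to $\mathbb C$. We write $\operatorname{Gr}$ for the graded object of the weight filtration, which is semisimple, and we ignore Tate twists.

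The group $\mathbb C^\times$ acts on $X^\beta$ by scaling. Let $\hbar$ be the generator of $H^2(B\mathbb C^\times)$. For an equivariant complex $\mathcal P$, put
$$\mathbb H(\mathcal P)=H^\bullet_{\mathbb C^\times}(X^\beta,\mathcal P)/(\hbar-1).$$
This is a $\mathbb Z/2$-graded vector space.

Every perverse sheaf $\mathcal P$ adapted to our stratification has a monodromy automorphism along the orbits of $\mathbb C^\times$, and $\mathcal P$ is equivariant exactly when this automorphism is trivial. Suppose that $\mathcal P$ is mixed with monodromy $\exp N$, where $N$ lowers weights by two. Then each $W_k\mathcal P/W_{k-2}\mathcal P$ is equivariant. Its extension class is a morphism
$$d:\operatorname{Gr}_k\mathcal P\to\operatorname{Gr}_{k-1}\mathcal P[1]$$
in the equivariant derived category.

**Lemma 3.2.** (a) *If $\mathcal P$ is pure and equivariant, then $H^\bullet_{\mathbb C^\times}(X^\beta,\mathcal P)$ is pure and free over $\mathbb C[\hbar]$. Its reduction modulo $\hbar$ is the stalk cohomology $H^\bullet(\mathcal P)_0$.*

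(b) *If $\mathcal P$ is mixed and equivariant, the cohomology of the complex $(\mathbb H(\operatorname{Gr}\mathcal P),d)$ has dimension at most $\dim H^\bullet(\mathcal P)_0$.*

(c) *If $\mathcal P$ has monodromy $\exp N$ as above, then $d^2=\hbar N$, up to a universal sign.*

*Proof.* Scaling contracts $X^\beta$ to the origin, so $H^\bullet(X^\beta,\mathcal P)=H^\bullet(\mathcal P)_0$. If $\mathcal P$ is pure, the standard estimates bound the weights of the left side from below and those of the right side from above, so both sides are pure. The Leray spectral sequence over $B\mathbb C^\times$ then degenerates, which gives (a).

In (b), the weight spectral sequence for equivariant cohomology degenerates at $E_2$, by (a). So the cohomology in question has the dimension of $\mathbb H(\mathcal P)$. The Leray spectral sequence gives the bound.

For (c), choose local sections of the $\mathbb C^\times$-torsor over the Borel construction, and logarithms of their transition functions. Restrict $W_k\mathcal P/W_{k-3}\mathcal P$ to the sections, and use the logarithms to identify the restrictions on overlaps. On a triple overlap, the identifications fail to be compatible by $\exp(\nu N)=1+\nu N$, where $\nu$ is an integral Čech cocycle representing $\hbar$. The obstruction to this gluing is the Yoneda product of the two extension classes, which is $d^2$. ∎

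The sign in (c) plays no role below, and we take it to be $+$.

**Lemma 3.3.** *Let $\mathcal P,\mathcal P'$ be simple perverse sheaves. If neither support contains the other, then $\operatorname{Ext}^1(\mathcal P,\mathcal P')=0$. Otherwise, let $Z$ be the open stratum of the smaller support. Then a class in $\operatorname{Ext}^1(\mathcal P,\mathcal P')$, equivariant or not, is determined by its pull-back to any étale neighbourhood of the generic point of $Z$.*

*Proof.* Forgetting equivariance is injective on $\operatorname{Ext}^1$, since $\mathbb C^\times$ is connected. Let $i$ be the inclusion of the intersection of the supports, so that
$$\operatorname{Ext}^1(\mathcal P,\mathcal P')=\operatorname{Hom}(i^*\mathcal P,i^!\mathcal P'[1]).$$
If the intersection is smaller than the support of $\mathcal P$, then $i^*\mathcal P$ lies in negative perverse degrees, and dually for $\mathcal P'$. This proves the first assertion. It also shows that, when one support is strictly contained in the other, a class is a map of perverse sheaves to or from a simple sheaf supported on $\bar Z$. Such a map is determined generically.

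If the supports are equal, the extension has no subobject or quotient of smaller support. So it is the intermediate extension of its restriction to a dense open set, and that restriction splits if it does so on a finite cover. ∎

We define $M_\beta=\mathbb H(\mathcal I_\beta)$ if $\ell\mid c(\beta)$. For the other $\beta$, the monodromy of $\mathcal I_\beta$ is the scalar $\epsilon^{c(\beta)}\ne1$, so its stalk at the origin vanishes, and we put $M_\beta=0$. Let $M=\bigoplus_\beta M_\beta$. By 1.1(a), 3.1 and 3.2(a), the even and odd parts of $M_\beta$ have the same dimensions as those of $H_\bullet(u^+)_\beta$.

## 4. More Sheaves

Let $R=\mathbb C[[\eta]]$, and write $\mathcal L_R=\mathcal L_\beta(\epsilon e^\eta)$, taken with coefficients in $R$. Since $j$ is affine, $j_!\mathcal L_R$ and $j_*\mathcal L_R$ are torsion-free perverse sheaves. Define
$$\mathcal E_\beta=\operatorname{im}(j_!\mathcal L_R\to j_*\mathcal L_R).$$
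This sheaf is torsion-free, and after inverting $\eta$ it is the sheaf in 3.1 for a transcendental $\zeta$. The $\mathcal E_\beta$ factorise over $R$, because external products over $R$ of torsion-free perverse sheaves are again torsion-free and perverse.

By the Artin–Rees lemma, $\mathcal E_\beta/\eta^s$ equals $j_{!*}(\mathcal L_R/\eta^{s'})/\eta^s$ for large $s'$. It is therefore a mixed Hodge module, on which $\eta$ lowers weights by two. Passing to the limit in $s$, we obtain $\mathcal G_\beta=\operatorname{Gr}\mathcal E_\beta$. We say that the part of weight $|\beta|-p$ has *depth* $p$.

Since $\mathcal E_\beta$ is a quotient of $j_!\mathcal L_R$, all depths are non-negative, and the part of depth zero is $\mathcal I_\beta$. Since morphisms are strict for weights, $\mathcal G_\beta$ is free over $\mathbb C[\eta]$. From now on, tensor products and exterior powers are taken over $\mathbb C[\eta]$.

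The $\mathcal G_\beta$ factorise, and under factorisation
$$d=d\boxtimes1+1\boxtimes d.\tag{4}$$
The twisting local system does not contribute to (4), since it has no two consecutive weights. If $\ell\mid c(\beta)$, the monodromy of $\mathcal E_\beta$ is $e^{c(\beta)\eta}$. So 3.2(c) gives
$$d^2=c(\beta)\,\eta\quad\text{on }\mathbb H(\mathcal G_\beta).\tag{5}$$

For $|\gamma|\ge2$, let $J_\gamma$ be the multiplicity space in $\mathcal G_\gamma$ of the sheaf $\mathbb C_X[1]$ on the main diagonal $X\subset X^\gamma$. It is a free $\mathbb C[\eta]$-module of finite rank, in positive depths. We write $a$ for any of the finite maps
$$X^k\times X^{\beta'}\to X^\beta,\qquad (z_1,\dots,z_k,D)\mapsto\textstyle\sum\gamma_pz_p+D .$$

**Proposition 4.1.** *The rank of $J_\gamma$ is the multiplicity of $\alpha$ if $\gamma=\ell\alpha$ for a positive root $\alpha$, and is zero otherwise. Moreover,*
$$\mathcal G_\beta\cong\bigoplus_{k\ge0}\Big(\bigoplus_{\gamma_1+\dots+\gamma_k+\beta'=\beta}J_{\gamma_1}\otimes\dots\otimes J_{\gamma_k}\otimes a_*\big(\mathbb C_X[1]^{\boxtimes k}\boxtimes\mathcal I_{\beta'}\big)[\eta]\Big)^{\Sigma_k},\tag{6}$$
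*compatibly with factorisation. Here $\Sigma_k$ is the symmetric group, and $[\eta]$ denotes extension of scalars to $\mathbb C[\eta]$.*

*Proof.* We use induction on $|\beta|$, so we may assume the first assertion for $|\gamma|<|\beta|$.

Both sides of (6) are semisimple. It therefore suffices to compare, for each stratum $Z$, the local systems on $Z$ given by the summands with support $\bar Z$. Suppose that $Z$ has clusters $\gamma_1,\dots,\gamma_k$. By factorisation, the local system for $\mathcal G_\beta$ is the descent of
$$J_{\gamma_1}\otimes\dots\otimes J_{\gamma_k}\otimes\big(\mathbb C_X[1]^{\boxtimes k}\boxtimes\mathcal L_{\beta'}(\epsilon)\big)[\eta],$$
twisted as in Section 3. If $Z$ is the main diagonal, there is no twist. Otherwise, either this local system is zero, or all the $\gamma_p$ lie in $\ell\hat Q$ and the twist is canonically trivial. This proves (6).

Now reduce (6) modulo $\eta$ and take Euler characteristics of stalks at the origin. On the left we get the coefficient of $e^{-\beta}$ in $D_1$, by flatness, 3.1 and 1.1(b). On the right, the shifts turn $\Sigma_k$-invariants into exterior powers. So we get the coefficient of $e^{-\beta}$ in the product of (2) with $\prod_\gamma(1-e^{-\gamma})^{\operatorname{rank}J_\gamma}$. Comparing the two gives the rank of $J_\beta$. ∎

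## 5. The Basic Lemma

Let $J=\bigoplus_\gamma J_\gamma$. Choose a basis $(x_r)$ of $J$ which is homogeneous for the depth, with $x_r\in J_{\gamma_r}$. By (6),
$$\bigoplus_{\ell\mid c(\beta)}\mathbb H(\mathcal G_\beta)=\textstyle\bigwedge J\otimes M[\eta].$$
We write $x_r$ also for exterior multiplication by $x_r$, and $\partial_r$ for the corresponding contraction.

**Lemma 5.1.** *On this space,*
$$d=\sum_rx_r\otimes E_r+\eta\sum_r\partial_r\otimes F_r+(B^++B^-)\otimes1.\tag{7}$$
*Here $E_r$ and $F_r$ are even operators on $M[\eta]$, of degrees $-\gamma_r$ and $\gamma_r$. The $B^\pm$ are operators on $\bigwedge J$ which preserve the $\hat Q$-degree and change the exterior degree by $\pm1$. If $x_r$ has depth one, then $E_r$ and $F_r$ preserve $M$. If $x_r$ has greater depth, then $E_r=0$.*

*Proof.* We first find the components of $d$ on $\mathcal G_\gamma$ whose source or target is the diagonal sheaf $\mathbb C_X[1]$. By 4.1, we may assume that $\gamma\in\ell\hat Q$.

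Let $\mathcal P$ be a summand of (6) with $k$ clusters and remainder $\beta'$. A non-zero morphism $\mathcal P\to\mathbb C_X[2]$ requires $H^{-2}(\mathcal P)_0\ne0$. By 3.1, this forces $H_{2-k}(u^+)_{\beta'}\ne0$. Now $H_1(u^+)$ lives in the degrees $\alpha_i$, whereas $\beta'\in\ell\hat Q$. So either $k=0$, or $k=2$ and $\beta'=0$. The same holds, by duality, for morphisms in the other direction.

There are thus four kinds of component. The first two *create* a cluster from $\mathcal I_\gamma$, or *absorb* it into $\mathcal I_\gamma$. The other two *split* one cluster into two, or *merge* two into one.

For any $\beta'$, let
$$\phi:\mathcal I_{\beta'+\gamma}\to J_\gamma\otimes a_*(\mathbb C_X[1]\boxtimes\mathcal I_{\beta'})[1],\qquad \psi:J_\gamma\otimes a_*(\mathbb C_X[1]\boxtimes\mathcal I_{\beta'})\to\mathcal I_{\beta'+\gamma}[1]$$
be the components of $d$, with scalars extended to $\mathbb C[\eta]$. Define a morphism $d'$ on the right-hand side of (6) as the sum of the following terms: $\phi$, applied to the last factor; $\psi$, applied to one cluster and the last factor; splitting, applied to one cluster; and merging, applied to two. In each term we take the identity on the other factors, and push forward by $a$.

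We claim that $d=d'$. By 3.3, it is enough to compare, near each stratum $Z$, the components whose source or target has support $\bar Z$. Let $Z$ have clusters $\gamma_1,\dots,\gamma_k$, and use the étale neighbourhood consisting of the disjoint tuples in $X^{\gamma_1}\times\dots\times X^{\gamma_k}\times X^{\beta'}$ whose last entry has no clusters.

By (4), $d$ acts there on one factor $\mathcal G_{\gamma_p}$ at a time. So the components in question are those of the four kinds above for one $\gamma_p$, tensored with the identity. The same is true of $d'$, by (4) applied to $\phi$ and $\psi$. This proves the claim.

Applying $\mathbb H$ gives (7). The terms involving $E_r$ and $F_r$ come from $\phi$ and $\psi$, and $B^+$ and $B^-$ come from splitting and merging. The factor $\eta$ in (7) and the last two assertions follow because $d$ raises the depth by one. ∎

## 6. An Action of $\hat{\mathfrak g}$

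By 4.1, $J_{\ell\alpha_i}$ has rank one. We denote its basis element by $x_i$, and put
$$e_i=E_i,\qquad f_i=-\frac{F_i}{\ell^2(\alpha_i,\alpha_i)}\qquad(i\in\hat I).$$

**Theorem 6.1.** *The operators $e_i,f_i$ define an action of $\hat{\mathfrak g}$ on $M$ in which $M_\beta$ has weight $\lambda_\beta$. Every $x_r$ has depth one. The images of $\hat{\mathfrak n}^+$ and $\hat{\mathfrak n}^-$ are spanned by the $E_r$ and by the $F_r$, respectively, and*
$$\sum_rF_rE_r=c(\beta)\quad\text{on }M_\beta.\tag{8}$$

*Proof.* We substitute (7) into (5). Let $v\in M_\beta$. Then $dv=\sum x_rE_rv$, so
$$c(\beta)\eta v=\eta\sum_rF_rE_rv+\sum_{r,s}x_sx_rE_sE_rv+\sum_rB^+(x_r)E_rv.$$
Exterior degree zero gives (8). Exterior degree two shows that the $\mathbb C$-span $\mathfrak e$ of the $E_r$ is a Lie algebra.

Next, $B^+(x_j)=0$ for reasons of degree, so
$$d(x_jv)=\sum_rx_rx_jE_rv+\eta F_jv.$$
Apply $d$ again and take the coefficient of $\eta x_i$. The operator $B^-$ does not contribute, because $\alpha_i$ is not a sum of two positive roots. We get
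$$\delta_{ij}\sum_rF_rE_rv-F_jE_iv+E_iF_jv=\delta_{ij}\,c(\beta+\ell\alpha_j)\,v.$$
By (1),
$$c(\beta+\ell\alpha_i)-c(\beta)=-\ell^2(\alpha_i,\alpha_i)\,\lambda_\beta(\check\alpha_i).$$
Together with (8), this gives
$$[e_i,f_j]=\delta_{ij}\,\lambda_\beta(\check\alpha_i)\quad\text{on }M_\beta.$$
In particular $E_i\ne0$, so $x_i$ has depth one. Thus $M$ is a representation of the Lie algebra defined like $\hat{\mathfrak g}$ but without the Serre relations.

The subrepresentation generated by $M_0=\mathbb C$ has $L(\lambda_0)$ as its irreducible quotient, and $\hat{\mathfrak n}^+$ acts faithfully on $L(\lambda_0)$. Hence the Lie subalgebra $\mathfrak e'\subset\mathfrak e$ generated by the $e_i$ maps onto $\hat{\mathfrak n}^+$. For every positive root $\alpha$ we therefore have
$$\operatorname{mult}\alpha\le\dim\mathfrak e'_\alpha\le\dim\mathfrak e_\alpha\le\#\{r:\gamma_r=\ell\alpha,\ x_r\text{ has depth one}\}\le\operatorname{mult}\alpha,$$
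where the last inequality is 4.1. So equality holds throughout. Every $x_r$ has depth one, and $\mathfrak e=\mathfrak e'\cong\hat{\mathfrak n}^+$.

Finally, the part of $d^2(x_rx_sv)$ of exterior degree zero vanishes. This says that $[F_r,F_s]$ lies in the span of the $F$'s, with coefficients given by $B^-(x_rx_s)$. The same count of dimensions shows that this span is generated by the $f_i$ and is isomorphic to $\hat{\mathfrak n}^-$. In particular, the Serre relations hold on $M$. ∎

## 7. A Hermitian Form

Let $n=|\beta|$. The unitary metric on $\mathcal K_\epsilon$ and the external product of $n$ copies of the product pairing on $\mathbb C_X[1]$ give a pairing $\mathcal I_\beta\otimes\bar{\mathcal I}_\beta\to\mathbb C[2n]$. By construction, it is compatible with factorisation. Equivariant integration over $X^\beta$ is defined once $\hbar$ is inverted, since the origin is the only fixed point. Putting $\hbar=1$, we obtain a sesquilinear form $\langle\ ,\ \rangle$ on $M_\beta$.

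Since $\hbar$ has Hodge type $(1,1)$, the space $M_\beta$ is also graded by the difference $b=p-q$ of the Hodge indices.

**Proposition 7.1.** *There is a canonical orthogonal decomposition $M_\beta=\bigoplus_mM^m_\beta$, with $M^m_\beta\cong H_m(u^+)_\beta$, which has the following properties.*

(a) *The image of $H^{-m}_{\mathbb C^\times}(X^\beta,\mathcal I_\beta)$ in $M_\beta$ is $M_\beta^m\oplus M_\beta^{m+2}\oplus\cdots$.*

(b) *The components of $M^m_\beta$ with different Hodge differences are orthogonal. If $v\in M_\beta^m$ is non-zero, with Hodge difference $b$, then $\langle v,v\rangle$ is a positive multiple of*
$$\kappa^{|\beta|}\,(\sqrt{-1})^{-b}\,(-1)^{m(m+1)/2}.$$

(c) *If $v\in M_\beta^m$, then $\langle f_iv,v'\rangle=\kappa_i\langle v,e_iv'\rangle$ for all $v'$.*

*Here $\kappa$ and the $\kappa_i$ are non-zero constants which do not depend on $\beta$, and depend on $m$ only through its parity. In particular, the form is non-degenerate.*

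*Proof.* We may assume that $n>0$. The quotient of $X^\beta\setminus\{0\}$ by $\mathbb C^\times$ is the quotient of $\mathbb P^{n-1}$ by a product of symmetric groups. So the equivariant cohomology of $\mathcal I_\beta$ over $X^\beta\setminus\{0\}$ is the invariant part, which we call $IH$, of the intersection cohomology of $\mathbb P^{n-1}$ with coefficients in a local system of finite order. The class $\hbar$ acts on it as the hyperplane class.

The costalk of $\mathcal I_\beta$ at the origin lies in positive degrees. Hence, for $m>0$, restriction is an isomorphism
$$H^{-m}_{\mathbb C^\times}(X^\beta,\mathcal I_\beta)\cong IH^{n-m}.$$
Let $M^m_\beta$ be the image in $M_\beta$ of the primitive part, that is, of the kernel of $\hbar^m$ on $IH^{n-m}$. The stalk of $\mathcal I_\beta$ lies in negative degrees. So the hard Lefschetz theorem [23] and 3.2(a) show that the primitive parts freely generate the equivariant cohomology over $\mathbb C[\hbar]$. This gives the decomposition and (a).

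Classes $v,v'$ of degrees $-m,-m'$ are orthogonal if $m+m'$ is odd. Otherwise, $\langle v,v'\rangle$ is a non-zero multiple of
$$\int_{\mathbb P^{n-1}}\hbar^{(m+m')/2-1}\,v\bar v'.$$
For primitive classes this vanishes unless $m=m'$.

When $m=m'$, the Hodge–Riemann relations [23] give the orthogonality in (b), and show that for $v=v'$ the integral has phase $(\sqrt{-1})^{-b}(-1)^{\binom{n-m}2}$. Commuting the $n$ shifts contributes $(-1)^{\binom n2}$, together with the $n$th power of a sign depending on the parity of $m$. Since
$$\binom{n-m}2=\binom n2-nm+\binom{m+1}2,$$
we obtain (b).

For (c), compare the adjoint of the component of $\psi$ which defines $F_i$ with the component of $\phi$ which defines $E_i$. When $\beta=0$, both are non-zero elements of an $\operatorname{Ext}^1$ group dual to $H_2(u^+)_{\ell\alpha_i}$, which is one-dimensional. So they are proportional. By (4) and 3.3, they are proportional with the same constant for every $\beta$. Equivariant integration is compatible with finite maps and with products, so (c) follows. ∎

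From now on we identify $M$ with $H_\bullet(u^+)$ by means of 7.1.

## 8. Cohomology

We can now state our main results.

**Theorem 8.1.** *As a representation of $\hat{\mathfrak g}$,*
$$H_\bullet(u^+)\cong\bigoplus_{w\in W^\ell}L(w\rho/\ell-\rho).$$
*The part of degree $\beta$ is the weight space of weight $\lambda_\beta$. The summand $L_w$ has parity $l(w)$, and its highest weight vector lies in $H_{l(w)}(u^+)_{\rho-w\rho}$.*

By 2.1(b), different summands have no weight in common. So $L_w$ is the direct sum of the spaces $L_w^p=L_w\cap H_{l(w)+2p}(u^+)$.

**Theorem 8.2.** *Let $w\in W^\ell$. Then $L^p_w=0$ for $p<0$, and*
$$\hat{\mathfrak n}^+L_w^p\subset L_w^p\oplus L_w^{p-1},\qquad\hat{\mathfrak n}^-L_w^p\subset L_w^p\oplus L_w^{p+1}.$$
*Normalise the contravariant Hermitian form of $L_w$ to be positive on the highest weight vector. Then the $L_w^p$ are mutually orthogonal, and the form is definite of sign $(-1)^p$ on $L^p_w$.*

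To prove 8.1 we need a bound on singular vectors. Let $S_\beta$ be the subspace of $M_\beta$ killed by $\hat{\mathfrak n}^+$, and let $T_\beta=M_\beta\cap\hat{\mathfrak n}^-M$.

**Lemma 8.3.** *For every $\beta$, we have $\dim S_\beta/(S_\beta\cap T_\beta)\le1$.*

We first deduce the theorems from the lemma.

*Proof of 8.1.* We use superscripts $\pm$ for even and odd parts. Let $m_\beta^\pm$ be the multiplicity of $L(\lambda_\beta)$ as a composition factor of $M^\pm$. By (3),
$$m_\beta^+-m_\beta^-=\begin{cases}(-1)^{l(w)}&\text{if }\beta=\rho-w\rho\text{ with }w\in W^\ell,\\0&\text{otherwise.}\end{cases}\tag{9}$$
We claim that $m^+_\beta$ and $m^-_\beta$ are never both non-zero. Suppose that they are, with $|\beta|$ minimal.

The sum of the $M_{\beta'}$ with $\beta'\equiv\beta$ modulo $\ell\hat Q$ is a subrepresentation. By (9), 2.1(b) and minimality, it has at most one composition factor $L(\lambda_{\beta'})$ with $|\beta'|<|\beta|$. So the $M_{\beta'}$ with $|\beta'|<|\beta|$ in this class generate either zero or a highest weight representation of a single parity. Its weight space of weight $\lambda_\beta$ is $T_\beta$, and that of its maximal proper subrepresentation is $S_\beta\cap T_\beta$.

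By 7.1(c), $S_\beta$ is the orthogonal complement of $T_\beta$. Hence
$$m_\beta^\pm=\operatorname{codim}T_\beta^\pm+\dim(S_\beta\cap T_\beta)^\pm=2\dim(S_\beta\cap T_\beta)^\pm+s^\pm,\tag{10}$$
where $s^\pm=\dim\big(S_\beta/(S_\beta\cap T_\beta)\big)^\pm$. By 8.3, $s^++s^-\le1$.

If $T_\beta=0$, then (10) gives $m^+_\beta+m^-_\beta\le1$, a contradiction. If $T_\beta\ne0$, the class of $\beta$ contains an element $\rho-w\rho$ of smaller height with $w\in W^\ell$. Then $m_\beta^+=m^-_\beta$, by (9) and 2.1(b). In the parity in which $T_\beta$ vanishes, (10) forces the multiplicity and the number $s^\pm$ to equal $1$. In the other parity, $s^\mp$ is then zero, and (10) shows that the multiplicity is even. This contradiction proves the claim.

By (9) and 2.1(b), the subrepresentation attached to each class modulo $\ell\hat Q$ is therefore zero or a single $L_w$, of parity $l(w)$.

Finally, let $\beta=\rho-w\rho$ with $w\in W^\ell$. Then $M_{\beta-\gamma}=0$ for all non-zero $\gamma\in\ell\hat Q^+$. By (6), the stalk of $\mathcal E_\beta/\eta$ at the origin is that of $\mathcal I_\beta$, which is one-dimensional. By 1.1(b) and semicontinuity, it lies in degree $-l(w)$. ∎

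*Proof of 8.2.* The operator $f_i$ comes from a morphism of Hodge structures, so it shifts the Hodge difference by a constant, determined by $x_i$. Hence the Hodge difference on $L_w$ is an affine function of the weight.

By 7.1(c), on the weight space $\Lambda_w-\sum n_i\alpha_i$, the form $\langle\ ,\ \rangle$ is a fixed multiple of $\prod\kappa_i^{n_i}$ times the contravariant form. So the $L_w^p$ are orthogonal. By 7.1(b), the contravariant form is definite on the weight space $\Lambda_w-\nu$ of $L_w^p$, with sign $(-1)^p\chi(\nu)$. Here $\chi$ is a character of $\hat Q$ which depends only on the parity of $l(w)$.

To find $\chi(\alpha_i)$, take $w=1$ or $w=s_i$, both of which lie in $W^\ell$. In the degrees $\mathbb N\alpha_i$, the homology of $u^+$ is that of $\mathbb C[e]/(e^\ell)$. So, if $v$ is the highest weight vector, then $f_iv\in L^1_w$. The square of its length, relative to that of $v$, is $\Lambda_w(\check\alpha_i)=\pm1/\ell-1<0$. Hence $\chi=1$.

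In equivariant cohomology, $F_r$ has degree $0$ and $E_r$ has degree $2$. By 7.1(a) and 6.1, it follows that $\hat{\mathfrak n}^-$ does not lower $p$, and that $\hat{\mathfrak n}^+$ lowers it by at most one. Taking adjoints gives the bounds in the other direction. Since $\hat{\mathfrak n}^-$ generates $L_w$ from a vector of $L^0_w$, negative values of $p$ do not occur. ∎

*Proof of 8.3.* By 6.1, $S_\beta$ is the common kernel of the $E_r$, and $T_\beta$ is the sum of the images of the $F_r$. If $c(\beta)\ne0$, then $S_\beta=0$ by (8).

Suppose that $c(\beta)=0$. Then $\mathcal P=\mathcal E_\beta/\eta^s$ is equivariant for every $s$, and $\mathbb H(\operatorname{Gr}\mathcal P)=\mathbb H(\mathcal G_\beta)/\eta^s$. By (7), the elements of $S_\beta[\eta]$ are cycles for $d$, and the part of exterior degree zero of any boundary lies in $T_\beta[\eta]$. So 3.2(b) gives
$$s\cdot\dim S_\beta/(S_\beta\cap T_\beta)\le\dim H^\bullet(\mathcal E_\beta/\eta^s)_0.$$
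The stalk cohomology of $\mathcal E_\beta$ is a finitely generated $R$-module. By 3.1 and 1.1(b), its rank is at most one. The right-hand side is therefore at most $s$ plus a constant, and the lemma follows on letting $s\to\infty$. ∎

*Remark.* The cohomology of the Borel part of $u$ is the part of $H^\bullet(u^+)$ fixed by the $k_i$. This is the part with $\beta\in\ell Q+\mathbb Z\delta$, which by 2.1(b) is the summand $w=1$. So it vanishes in odd degrees, and the irreducible representation $L(\rho/\ell-\rho)$ replaces the polynomial ring of Ginzburg and Kumar. For $\mathfrak g$ itself and $\ell$ greater than the Coxeter number, the corresponding representation is a Verma module, in agreement with their result.

We turn to the whole Frobenius kernel. We work with $\hat Q$-graded $u$-modules on whose part of degree $\lambda$ each $k_i$ acts by $\epsilon^{(\alpha_i,\lambda)}$. For $\nu\in\hat Q$, let $\mathbb C_{\ell\nu}$ be the trivial module placed in degree $\ell\nu$, and put $H^m(u)_\nu=\operatorname{Ext}^m(\mathbb C_0,\mathbb C_{\ell\nu})$.

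**Theorem 8.4.** *The group $H^m(u)_\nu$ vanishes if $m$ is odd. The group $H^{2p}(u)_\nu$ has a complete filtration whose associated graded is*
$$\prod_{w\in W^\ell}\ \ \prod_{l(w)+p'+p''=p}\ \ \prod_\lambda\ \operatorname{Hom}\big((L_w^{p'})_\lambda,\,(L_w^{p''})_{\lambda-\nu}\big).$$

*Proof.* By inducing repeatedly from the Borel part, we obtain a resolution $P_\bullet$ of $\mathbb C_0$ by modules which are free over $u^-$ and have degrees in $-\hat Q^+$. Let $P_\bullet^{(s)}$ be the subcomplex generated by the degrees $-\beta$ with $|\beta|\le s$. Let $V(-\beta)$ be the module induced from the character $-\beta$ of the Borel part. Then $P_\bullet^{(s)}/P_\bullet^{(s-1)}$ is quasi-isomorphic to
$$\bigoplus_{|\beta|=s}V(-\beta)\otimes_{\mathbb C} H_\bullet(u^-)_\beta .$$

We have $u^-\cong u^+$ as algebras. By Shapiro's lemma, $\operatorname{Ext}^\bullet(V(-\beta),\mathbb C_{\ell\nu})$ is dual to $H_\bullet(u^+)_{\beta+\ell\nu}$. So the contribution of $\beta$ to $H^m(u)_\nu$ is the dual of
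$$\bigoplus_{m'+m''=m}H_{m'}(u^+)_\beta\otimes_{\mathbb C} H_{m''}(u^+)_{\beta+\ell\nu}.$$
By 8.1, the two factors of a non-zero term lie in the same $L_w$, so $m$ is even. All connecting homomorphisms therefore vanish, and the groups $\operatorname{Ext}^m(P_\bullet^{(s)},\mathbb C_{\ell\nu})$ form a surjective inverse system with limit $H^m(u)_\nu$. The weight spaces of $L_w^p$ are finite-dimensional, and identifying them with their duals gives the result. ∎

## 9. A Recursion Formula

It remains to compute the dimensions of the weight spaces of the $L_w^p$. Fix $w\in W^\ell$, put $\Lambda=\Lambda_w$, and let
$$Z_w=\sum_pt^p\operatorname{ch}L_w^p.$$
Thus, for $\beta\equiv\rho-w\rho$ modulo $\ell\hat Q$, the coefficient of $t^pe^{\lambda_\beta}$ in $Z_w$ is $\dim H_{l(w)+2p}(u^+)_\beta$. We write $[\ \cdot\ ]_\mu$ for the coefficient of $e^\mu$.

**Theorem 9.1.** *Let $\mu\in\Lambda-\hat Q^+$.*

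(a) *If $\|\mu+\rho\|^2<\|\Lambda+\rho\|^2$, then $[D_1Z_w]_\mu=0$.*

(b) *If $\|\mu+\rho\|^2\ge\|\Lambda+\rho\|^2$ and $\mu+\rho\notin\hat W(\Lambda)(\Lambda+\rho)$, then $[D_tZ_w]_\mu=0$.*

(c) *If $\mu+\rho=y(\Lambda+\rho)$ with $y\in\hat W(\Lambda)$, then $[D_tZ_w]_\mu=t^{\,l_\Lambda(y)}[D_1Z_w]_\mu$.*

*Together with $[Z_w]_\Lambda=1$, these equations determine $Z_w$.*

*Proof.* For $\mu\ne\Lambda$, each equation expresses a non-zero multiple of $[Z_w]_\mu$ in terms of the coefficients of higher weights. This gives the last assertion.

Let $C=\bigoplus C^{j,p}$, where $C^{j,p}$ is the part of weight $\mu$ of $\bigwedge^j\hat{\mathfrak n}^-\otimes L_w^p$ (over $\mathbb C$). Let $\partial$ be the Chevalley–Eilenberg boundary. By 8.2, $\partial=\partial_0+\partial_1$, where $\partial_0$ preserves $p$ and $\partial_1$ raises it by one. Both square to zero. Since $\partial_1$ preserves $p+j$, the graded Euler characteristics of the two complexes are
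$$\sum(-1)^jt^p\dim C^{j,p}=[D_1Z_w]_\mu,\qquad\sum(-1)^jt^{p+j}\dim C^{j,p}=[D_tZ_w]_\mu.\tag{11}$$

The contravariant form is positive definite on $\hat{\mathfrak n}^-$. So the induced form on $C$ is definite of sign $(-1)^p$ on $C^{j,p}$. Let $*$ denote adjoints for this form, and $\dagger$ adjoints for the positive definite form obtained by removing the signs. Then $\partial^*=\partial_0^\dagger-\partial_1^\dagger$.

Kostant's formula for the Laplacian ([20], Section 3.4) uses only the value of the Casimir operator on the representation. It states that
$$\partial\partial^*+\partial^*\partial=\tfrac12\big(\|\Lambda+\rho\|^2-\|\mu+\rho\|^2\big).$$
Put $\square_s=\partial_s\partial_s^\dagger+\partial_s^\dagger\partial_s$ for $s=0,1$. These operators are positive semi-definite. The part of Kostant's formula which preserves $p$ is
$$\square_0-\square_1=\tfrac12\big(\|\Lambda+\rho\|^2-\|\mu+\rho\|^2\big).\tag{12}$$
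If the right-hand side of (12) is positive, then $\square_0$ is invertible and $\partial_0$ is exact. If it is negative, then $\partial_1$ is exact. By (11), this proves (a), and also (b) in the case of strict inequality.

Suppose that the right-hand side of (12) is zero. Then $\mathcal H=\ker\square_0=\ker\square_1$ is bigraded, and both sums in (11) can be computed on $\mathcal H$. This space is killed by $\partial$ and $\partial^*$, so it consists of cycles orthogonal to all boundaries. The indefinite form is non-degenerate on it. Hence $\mathcal H$ embeds in $H_\bullet(\hat{\mathfrak n}^-,L_w)_\mu$. By 2.2, $\mathcal H$ is zero in case (b), and is concentrated in $j=l_\Lambda(y)$ in case (c). ∎

*Example.* Take $\mathfrak g=sl_2$ and $w=1$. The weights $\Lambda-\alpha_0$ and $\Lambda-\alpha_1$ fall under (b), and $\Lambda-\delta$ falls under (a). We find that
$$e^{-\Lambda}Z_1=1+te^{-\alpha_0}+te^{-\alpha_1}+2t\,e^{-\delta}+\cdots.$$
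So $u^+$ has two independent defining relations in degree $\ell\delta$, although $\delta$ has multiplicity one, and $H^4(u^+)$ vanishes in that degree. In particular, the classes of the relations $(e_0^+)^\ell=0$ and $(e_1^+)^\ell=0$ have cup product zero.

For $\ell=3$, the number of relations can be checked by hand. The algebra defined by the two cubic relations alone agrees with $u^+$ in all degrees below $3\delta$. In degree $3\delta$ it has dimension $14$, whereas $u^+$ has dimension $12$.
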